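# Zero noise limit for singular ODE in several dimensions: selection of attractors by Brownian and fractional noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an ODE in $\mathbb R^d$ whose drift is homogeneous of degree $\gamma\in(0,1)$, started at the singularity and perturbed by a small additive Brownian or fractional noise. Under a Lyapunov condition and a gap condition on the linearized flow, we prove that the noise acts asymptotically as a small random change of the initial point, with an absolutely continuous law. This describes the zero noise limit whenever the dynamics in self-similar variables is hyperbolic, which is the generic case for sources in dimensions two and three. Every attractor is selected with positive probability, and nothing else is. A mixing attractor contributes its SRB measure, whatever the Hurst index, while a closed orbit can prevent convergence. The proof combines the scheme of repeated attempts of Gassiat and Mądry with a volume estimate for shadowing orbits.

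## 1 Introduction

This paper is concerned with the limit as $\varepsilon\to0$ of the solution in $\mathbb R^d$ of

$$X^\varepsilon_t=\int_0^t f(X^\varepsilon_s)\,ds+\varepsilon W_t. \tag{1.1}$$

Here $W$ is a fractional Brownian motion (fBm) of index $H\in(0,1)$, Brownian motion included, and $f$ is continuous but not Lipschitz at the origin. The ODE $\dot x=f(x)$ may have many solutions starting from $0$, whereas (1.1) has only one. The problem of selection by noise [Fla11] is to find which of them survive in the limit.

In dimension one, Bafico and Baldi [BB82] showed that Brownian noise selects the extremal solutions. Delarue and Flandoli [DF14] gave a dynamical proof, based on the scale at which drift and noise balance. Fractional noise was treated by Pilipenko and Proske [PP18] and, with quantitative bounds and much more singular drifts, by Gassiat and Mądry [GM24].

In higher dimension there are no extremal solutions, and the problem has remained open even for Brownian noise and homogeneous drift. The selection results for Gaussian noise that we know require a special structure. Delarue and Maurelli [DM19] treat gradient fields, under conditions on the angular profile of the potential, and Pilipenko and Proske [PP21] treat asymptotically radial fields. Some structure is necessary, since selection can fail for general Hölder fields [GGS26].

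General homogeneous fields were studied by Drivas and Mailybaev [DrM21] and by Drivas, Mailybaev and Raibekas [DMR24]. The second paper shows that chaotic angular dynamics can produce a random limit which does not depend on the regularization. The regularizations used there act only inside a shrinking ball, so that the solution is deterministic once it has left. Additive noise is not covered.

Our aim is to describe the limit of (1.1) for homogeneous $f$, without gradient or radial structure. Let $f$ have degree $\gamma\in(0,1)$, and set

$$\beta=\frac1{1-\gamma},\qquad t_\varepsilon=\varepsilon^{1/(\beta-H)},\qquad x_\varepsilon=t_\varepsilon^\beta .$$

Let $\Phi$ be the flow of $f$ and $\phi$ the flow of $g(y)=f(y)-\beta y$, both on $\mathbb R^d\setminus\{0\}$. An orbit of $\phi$ which stays away from $0$ and $\infty$ yields a solution $t^\beta\phi_{\log t}(y)$ of the ODE that leaves the origin at once.

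**Theorem 1.1.** *Let $\gamma>1-\frac1{2H}$. Assume that $f(x)\cdot x>0$ for $x\ne0$, and that the chain recurrent set of $\phi$ is a finite union of hyperbolic basic sets. Then there is a random vector $\xi$, with a density, such that for a suitable coupling*

$$X^\varepsilon_t-\Phi_t(x_\varepsilon\xi)\to0\qquad\text{locally uniformly in }t.$$

*In the limit only the solutions associated with attractors of $\phi$ are charged, and each attractor has a positive weight. If the attractors are topologically mixing, then $X^\varepsilon$ converges in law to $t^\beta\phi_{\log t}(Y)$, where the law of $Y$ is the corresponding mixture of their SRB measures.*

To our knowledge this is new also for $H=1/2$. The statements of Section 2 are more general. They allow incoming directions and some non-hyperbolic dynamics, and for Brownian noise they include the continuation of a solution which collapses into the singularity, as in [DMR24].

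**Difficulties and outline of the proof**

The starting point is the method of [GM24]. After rescaling at the transition point $(t_\varepsilon,x_\varepsilon)$ of [DF14], the problem concerns the long time behaviour of the solution $X$ with $\varepsilon=1$. One then shows that $X$ escapes by repeating an attempt in three stages:

- **Stage 1: waiting.** We wait for a time at which the past of the noise is admissible. This device goes back to [Hai05, PR20].
- **Stage 2: push.** A displacement of the noise in a finite-dimensional Gaussian direction takes $X$ away from the origin.
- **Stage 3: staying out.** On geometrically growing time intervals, the drift dominates the noise forever.

The comparison principle used in [GM24] is not available here, and a Lyapunov function replaces it. We also use a push which leaves the later increments of $W$ unchanged.

In dimension one the proof would end there. In higher dimension the main question is where the solution goes. In logarithmic time it follows $\phi$ with an exponentially decaying error, but an unstable flow amplifies errors, and the noise never stops acting. We therefore use the push a second time. It shows that the position of $X$ has a density *conditionally on all the future increments of the noise*. Once these are frozen, we are left with a deterministic perturbation of $\phi$. We show that its orbits are shadowed by orbits of $\phi$, in a way that preserves absolute continuity.

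Shadowing of asymptotic pseudotrajectories is classical [Hir94, Ben99], and so is the avoidance of unstable equilibria in stochastic approximation [Pem90]. What we need is the law of the shadowing orbit. It is obtained from a nonautonomous variant of the volume lemma of Bowen and Ruelle [BR75].

**Outline of the paper.** Section 2 contains the results and some preliminaries. Section 3 proves that the solution escapes, and Section 4 constructs $\xi$. The main theorems are deduced in Section 5. The volume estimate and the examples are treated in Section 6.

### 1.1 Notation

Lebesgue measure is denoted by $m$. Processes take values in $C(\mathbb R_+,\mathbb R^d)$, with the topology of locally uniform convergence. We put $\tau_\varepsilon=\log(1/t_\varepsilon)$. The constant $C$ may change from line to line. Given a continuous path $w$ with $w_0=0$, a *solution driven by $w$* is any continuous path such that $x_t=x_0+\int_0^tf(x_s)ds+w_t$.

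## 2 Main result

Throughout, $0<\gamma<1$ and $\gamma>1-\frac1{2H}$. The field $f$ is smooth on $\mathbb R^d\setminus\{0\}$, and $f(\lambda x)=\lambda^\gamma f(x)$ for $\lambda\geq 0$. By [CG16] and localization, for each initial point the equation has almost surely a unique solution, path by path, and this solution is adapted. Note that $H<1<\beta$, and that

$$\phi_\tau(y)=e^{-\beta\tau}\Phi_{e^\tau-1}(y). \tag{2.1}$$

We always assume the following.

**(L)** There is a function $V\in C^1(\mathbb R^d\setminus\{0\})$, positively homogeneous of some degree $p\ge1$ and positive somewhere, such that $\nabla V\cdot f>0$ on $\mathbb R^d\setminus\{0\}$.

For a source, that is when $f(x)\cdot x>0$, one can take $V=|x|$. In general $V$ may change sign.

Let $\mathcal D$ be the set of points whose orbit enters $\{V>0\}$ without meeting the origin. Let $\mathcal A$ be the set of points whose $\phi$-orbit is defined on $\mathbb R$ and stays in a compact subset of $\mathbb R^d\setminus\{0\}$. This set is compact (Remark 3.5). The solutions which leave the origin at once are exactly the paths

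$$x^y_t=t^\beta\phi_{\log t}(y),\qquad y\in\mathcal A .$$

For a probability measure $\mu$ on $\mathcal A$, let $\mathbf P_\mu$ be the law of $x^Y$ when $Y$ has law $\mu$. Finally, let $\mathcal R$ be the chain recurrent set of $\phi$ restricted to $\mathcal A$.

**Definition 2.1.** A compact invariant set $\Lambda\subset\mathcal A$ is *split* if there is a continuous invariant decomposition $\mathbb R^d=E^c_y\oplus E^s_y$, $y\in\Lambda$, with constant dimensions, such that for $\tau\ge0$

$$\|D\phi_\tau|_{E^s}\|\le Ce^{-b_1\tau},\qquad \|D\phi_{-\tau}|_{E^c}\|\le Ce^{b_2\tau},\qquad\text{where }0\le b_2<\min(b_1,\beta-H).$$

**(S)** The set $\mathcal R$ is contained in a finite union of disjoint split sets.

**Theorem 2.2.** *Assume (L).*

1. *The laws of $X^\varepsilon$ are tight as $\varepsilon\to0$, and every limit point is carried by $\{x^y:y\in\mathcal R\}$.*
2. *Assume also (S). There exist $\kappa>0$ and, on some probability space, copies of the $X^\varepsilon$ and a random vector $\xi\in\mathcal D$ with a density, such that almost surely, for every $s>0$,*
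$$\sup_{t\le s}|X^\varepsilon_t-\Phi_t(x_\varepsilon\xi)|=O(t_\varepsilon^\kappa).$$

A *basic set* is either a hyperbolic equilibrium, or a compact, invariant, locally maximal, transitive hyperbolic set in which closed orbits are dense. It is split for every $H$: take for $E^s$ the stable bundle, for $E^c$ the sum of the unstable and flow directions, and $b_2=0$. Hence the next condition implies (S).

**(Hyp)** The set $\mathcal R$ is a finite union of disjoint basic sets.

**Theorem 2.3.** *Assume (L) and (Hyp). Let $\Lambda_1,\dots,\Lambda_N$ be those basic sets which are attractors, and $\mu_i$ their SRB measures. There are $p_1,\dots,p_N>0$, with sum one, such that the following holds.*

1. *Every limit point of the laws of $X^\varepsilon$ gives mass $p_i$ to $\{x^y:y\in\Lambda_i\}$.*
2. *If each $\Lambda_i$ is topologically mixing (equilibria are), then $\mathrm{Law}(X^\varepsilon)\to\sum_ip_i\mathbf P_{\mu_i}$.*
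3. *If each $\Lambda_i$ is either mixing or a closed orbit, then $\mathrm{Law}(X^\varepsilon)-\sum_ip_i\mathbf P_{\mu_i^\varepsilon}\to0$ weakly. Here $\mu_i^\varepsilon=\mu_i$ in the first case. In the second, $\mu_i^\varepsilon=(\phi_{\tau_\varepsilon})_*\nu_i$ for a fixed probability measure $\nu_i$ on $\Lambda_i$.*
4. *In all cases, $\frac1s\int_0^s\mathrm{Law}(X^{\exp(-r)})\,dr\to\sum_ip_i\mathbf P_{\mu_i}$ as $s\to\infty$.*

To give examples, write $f(r\theta)=r^\gamma\big(a(\theta)\theta+F(\theta)\big)$, where $F$ is a vector field on the unit sphere.

**Corollary 2.4.**

1. *Let $a>0$ and let $F$ be Morse–Smale. For $d=2,3$ this is an open and dense condition on $F$ [Pei62]. Then (L) and (Hyp) hold, and the $\Lambda_i$ correspond to the attracting equilibria and attracting closed orbits of $F$. An equilibrium $\theta_i$ contributes the ray $t\mapsto((1-\gamma)a(\theta_i)t)^\beta\theta_i$.*
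2. *Let $f=\nabla U$ with $U(r\theta)=r^{1+\gamma}h(\theta)$, where $h$ is a Morse function, positive somewhere, of which $0$ is not a critical value. Then $X^\varepsilon$ converges in law. The limit is carried by the rays through the positive local maxima of $h$, and it charges each of them.*
3. *Let $a\equiv\beta$. Then $\mathcal A$ is the unit sphere, on which $\phi$ is the flow of $F$. If the chain recurrent set of $F$ is a finite union of basic sets, (Hyp) holds. If $\|DF\|_\infty<\min(1,\beta-H)$, then (S) holds with no other assumption on $F$.*

Closed orbits can really destroy convergence.

**Proposition 2.5.** *Let $d=2$, $a\equiv\beta$ and $F=\omega\psi(\theta)\partial_\theta$, with $\psi$ smooth, positive and not constant. For all sufficiently small $\omega>0$, the law of $X^\varepsilon_1$ has no limit as $\varepsilon\to0$.*

Our last result is a counterpart, for additive noise, of the universality theorem of [DMR24]. It uses the following form of convergence to equilibrium, which holds under (Hyp) when there is a single attractor and it is mixing.

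**(E)** There is a probability measure $\mu$ on $\mathcal A$ such that $\phi_\tau(\xi)$ converges in law to $\mu$, for every random vector $\xi\in\mathcal D$ with a density.

We call a closed subset $O$ of the sphere *focusing* if $a<0$ on $O$ and the flow of $F$ maps $O$ into its interior at all positive times. An orbit of $f$ which enters the cone over $O$ reaches the origin in finite time.

**Theorem 2.6.** *Assume (L), (S) and (E).*

1. *The law of $X^\varepsilon$ converges to $\mathbf P_\mu$.*
2. *Let $H=1/2$, and start $X^\varepsilon$ instead from a point $x_0$ whose orbit enters the cone over a focusing set and reaches the origin at time $t_b$. Then $X^\varepsilon$ converges in law to the process equal to $\Phi_t(x_0)$ for $t<t_b$ and to $x^Y_{t-t_b}$ for $t\ge t_b$, where $Y$ has law $\mu$.*

**Remark 2.7.** The limit $\mathbf P_\mu$ does not involve $H$. It is also unchanged if $W$ is multiplied by an invertible matrix, since (L), (S) and (E) are invariant under linear changes of coordinates. For $d=4$, a chaotic example is given by Corollary 2.4(3), with an Axiom A flow without cycles on $S^3$ whose only attractor is a mixing suspension of Plykin's attractor.

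Focusing sets are compatible with (L). Let $z$ be the height on the sphere. Let $\psi(z)$ be smooth, equal to $-1$ for $z\le1/8$ and to $1$ for $z\ge1/2$, with $\psi'>0$ in between. Take $a=\beta\psi(z)$, and take $F$ such that $\dot z>0$ for $0<z\le1/2$ and $\dot z<0$ for $-1<z<0$. Then $V=|x|\psi(z)$ satisfies (L), the set $\{z\le-1/2\}$ is focusing, and $F$ is arbitrary inside the cap $\{z>1/2\}$.

**Remark 2.8.** We do not compute the weights $p_i$. We do not treat $\gamma\le0$, and we obtain no analogue of the tail estimates of [GM24]. Condition (L) excludes solutions which leave the origin and come back to it. Theorem 2.6(2) is proved only for Brownian noise.

From now on, $X$ denotes the solution with $\varepsilon=1$ and an arbitrary initial point $z\in\mathbb R^d$.

**Proposition 2.9.** *The process $(x_\varepsilon X_{t/t_\varepsilon})_{t\ge0}$ has the law of the solution with intensity $\varepsilon$ started from $x_\varepsilon z$.*

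*Proof.* Its drift is $f$ because $x_\varepsilon^{1-\gamma}=t_\varepsilon$. Its noise has the law of $\varepsilon W$ because $x_\varepsilon=\varepsilon t_\varepsilon^H$. ∎

### 2.1 Preliminaries

**Pathwise estimates.** By Young's inequality, every solution driven by $w$ satisfies

$$\sup_{[0,s]}|x|\le C\Big(|x_0|+s^\beta+\sup_{[0,s]}|w|\Big). \tag{2.2}$$

Normalize $V$ so that $|V(x)|\le|x|^p$, and set

$$\rho(x)=|x|^{1/\beta},\qquad v(x)=\operatorname{sgn}(V(x))\,|V(x)|^{1/(p\beta)} .$$

Both functions scale like a time, and $|v|\le\rho$.

**Lemma 2.10.** *There are $R\ge1$ and $c_0\in(0,1)$ with the following property. If $x$ is driven by $w$, $\rho(x_0)\ge R\ell>0$ and $\sup_{[0,\ell]}|w|\le\ell^\beta$, then $|x_t|\ge|x_0|/2$ on $[0,\ell]$ and $v(x_\ell)\ge v(x_0)+c_0\ell$.*

*Proof.* The statement is invariant under $x_t\mapsto\lambda^{-\beta}x_{\lambda t}$, so we may assume that $|x_0|=1$ and $\ell\le1/R$. By (2.2), $|x_t-x_0|\le C\ell$ on $[0,\ell]$. For $R$ large this gives the first claim, as well as

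$$x_\ell-x_0=\ell f(x_0)+O(\ell^2+\ell^\beta).$$

Since $\beta>1$ and $\nabla V\cdot f$ is bounded below on the sphere, $V(x_\ell)-V(x_0)\ge c\ell$ for $R$ large. Finally, the derivative of $u\mapsto\operatorname{sgn}(u)|u|^{1/(p\beta)}$ is bounded below on bounded sets, because $p\beta>1$. ∎

**The push.** We use the representation

$$W_t=c_H\int_{\mathbb R}\big((t-r)_+^{H-1/2}-(-r)_+^{H-1/2}\big)\,dB_r,\qquad t\in\mathbb R,$$

and let $\mathcal F_t$ be generated by the increments of $B$ before time $t$. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then

$$\chi(t)=c_H\int_0^t(t-r)^{H-1/2}u(r)\,dr\quad(t\ge0)\qquad\text{for some }u\in L^2(\mathbb R_+). \tag{2.3}$$

Indeed, by the composition rule for fractional integrals, one can take for $u$ a multiple of $\int_0^t(t-r)^{1/2-H}\chi''(r)dr$. This function is locally bounded, and it is $O(t^{-1/2-H})$ at infinity because $\int\chi''=0$. We extend $u$ by zero to negative times.

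**Two results from dynamics.** Both are applied after modifying $g$ outside a large annulus.

*Limit sets* ([BH96]; [Ben99, Theorem 5.7]). Let $Y$ be a continuous precompact path such that $\sup_{0\le s\le L}|Y_{\tau+s}-\phi_s(Y_\tau)|\to0$ as $\tau\to\infty$, for every $L$. Then its limit set is compact, connected and invariant, and the flow restricted to it is chain transitive.

*Basic sets* [BR75, Section 5]. Let $\Lambda$ be a basic set of a $C^2$ flow, and $W^s(\Lambda)$ the set of points whose orbits converge to it.

- If $\Lambda$ is not an attractor, then $m(W^s(\Lambda))=0$.
- If it is an attractor, then the time averages along $m$-almost every orbit in $W^s(\Lambda)$ converge to one invariant probability measure $\mu$, the SRB measure.
- If the attractor is topologically mixing, then $(\phi_\tau)_*\nu\to\mu$ for every probability measure $\nu\ll m$ on $W^s(\Lambda)$.

For an equilibrium these facts follow from the stable manifold theorem, and $\mu$ is a Dirac mass.

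## 3 Escape from the singularity

This section only uses (L). The constants $\delta$ and $c_1$ are those of the deterministic Lemma 3.4 below.

**Proposition 3.1.** *For every initial point, almost surely,*

$$c_1\le\liminf_{t\to\infty}t^{-\beta}|X_t|\le\limsup_{t\to\infty}t^{-\beta}|X_t|\le C .$$

Fix $K\ge1$. For $n\in\mathbb N$ and $e\in\mathbb R^d$, let

$$G_n(e)=\{\,|W_{n+t}-W_n-\chi(t)e|\le K(1+t)\ \text{ for all }t\ge0\,\}.$$

We call $n$ *admissible* if

$$|W_{n-t}-W_n|\le K(1+t)\ \text{ for all }t\ge0,\qquad\text{and}\qquad\mathbb P(G_n(0)\mid\mathcal F_n)\ge\tfrac12 .$$

This event belongs to $\mathcal F_n$. Since $\beta>1$, we can choose $M\ge1$ and then $\ell\ge1$, depending on $K$, so that for all $t\ge0$

$$K(1+t)\le\delta(M+t)^\beta,\qquad K(1+\ell)\le\ell^\beta,\qquad c_0\ell\ge2M,\qquad 2K(1+\ell+t)\le\delta\big(\tfrac{c_0\ell}2+t\big)^\beta. \tag{3.1}$$

*Proof of Proposition 3.1.* The upper bound follows from (2.2). Let $\mathcal E$ be the event that the lower bound holds. By Lemmas 3.3 and 3.4 and the last inequality in (3.1), there is $\lambda>0$ such that, for all large $n$,

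$$\mathbb P(\mathcal E\mid\mathcal F_n)\ge\lambda\qquad\text{on }\{n\text{ is admissible}\}.$$

By Lévy's zero–one law, the left-hand side tends to $\mathbf 1_{\mathcal E}$. So $\mathcal E$ holds almost surely on the event that infinitely many $n$ are admissible. By Fatou's lemma this event has probability at least the number $\pi_K$ of Lemma 3.2. We conclude by letting $K\to\infty$. ∎

### 3.1 Stage 1

**Lemma 3.2.** *The probability $\pi_K$ that $n$ is admissible does not depend on $n$, and $\pi_K\to1$ as $K\to\infty$. There is a deterministic $n_0$ such that $v(X_n)>-M$ at every admissible $n\ge n_0$.*

*Proof.* The first claim follows from stationarity of the increments, the almost sure finiteness of $\sup_t|W_t|/(1+|t|)$, and Markov's inequality.

Suppose that $n$ is admissible and $v(X_n)\le-M$. The path $(X_{n-t})_{0\le t\le n}$ solves the equation with drift $-f$, driven by $W_{n-t}-W_n$. By (3.1), Lemma 3.4 applies to it with $(-f,-V)$ in place of $(f,V)$. It gives $|z|\ge c_1(M+n)^\beta$, which is false for large $n$. ∎

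### 3.2 Stage 2

**Lemma 3.3.** *There is $\lambda>0$ such that, whenever $n\ge n_0$ is admissible, the following has probability at least $\lambda$ given $\mathcal F_n$. For some $s\in\{n+1,n+\ell\}$,*

$$v(X_s)\ge\tfrac{c_0\ell}2,\qquad |W_{s+t}-W_s|\le2K(1+\ell+t)\ \text{ for all }t\ge0 .$$

*Proof.* Suppose first that $\rho(X_n)\ge R\ell$. On $G_n(0)$, Lemmas 2.10 and 3.2 give $v(X_{n+\ell})\ge c_0\ell-M\ge c_0\ell/2$. The bound on the noise holds with $s=n+\ell$, and $G_n(0)$ has conditional probability at least $1/2$.

Suppose now that $\rho(X_n)<R\ell$. Fix $e$ with $V(e)>0$. On $G_n(Ae)$, the bound (2.2) gives $\sup_{[n,n+1]}|X|=O(A)$ as $A\to\infty$. Hence

$$X_{n+1}=Ae+O(A^\gamma), \tag{3.2}$$

with a deterministic constant independent of $n$. We fix $A$ so large that this forces $v(X_{n+1})\ge c_0\ell/2$. As $\chi$ is constant after time $1$, the bound on the noise holds with $s=n+1$, whatever the value of $A$.

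By (2.3), adding $Ae\,u(r-n)\,dr$ to $dB_r$ transforms $G_n(0)$ into $G_n(Ae)$ and does not affect $\mathcal F_n$. The Cameron–Martin formula and the Cauchy–Schwarz inequality give

$$\mathbb P(G_n(Ae)\mid\mathcal F_n)\ge\mathbb P(G_n(0)\mid\mathcal F_n)^2\exp\big(-A^2|e|^2\|u\|_{L^2}^2\big). \tag{3.3}$$

The right-hand side is bounded below when $n$ is admissible. ∎

### 3.3 Stage 3

**Lemma 3.4.** *There are $\delta,c_1>0$ with the following property. Let $M>0$ and $s\le\infty$, and let $x$ be driven by $w$. If $v(x_0)\ge M$ and $|w_t|\le\delta(M+t)^\beta$ on $[0,s]$, then $|x_t|\ge c_1(M+t)^\beta$ on $[0,s]$. The same holds for $(-f,-V)$.*

*Proof.* We may assume $s=\infty$, by keeping $w$ constant after time $s$ and extending $x$ with Peano's theorem. Put $\alpha=c_0/R$, and define

$$s_0=0,\qquad \ell_k=\alpha(M+s_k),\qquad s_{k+1}=s_k+\ell_k .$$

Choose $\delta$ such that $2\delta(1+1/\alpha)^\beta\le1$. Then the increments of $w$ on $[s_k,s_{k+1}]$ are at most $\ell_k^\beta$.

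We claim that $v(x_{s_k})\ge c_0(M+s_k)$ for all $k$. This is true for $k=0$. If it is true for $k$, then $\rho(x_{s_k})\ge R\ell_k$, and Lemma 2.10 gives it for $k+1$. The same lemma shows that, on $[s_k,s_{k+1}]$,

$$|x_t|\ge\tfrac12c_0^\beta(M+s_k)^\beta\ge\tfrac12\Big(\frac{c_0}{1+\alpha}\Big)^\beta(M+t)^\beta .$$

We have only used that $\nabla V\cdot f>0$, which is also true for $(-f,-V)$. ∎

**Remark 3.5.** Let $x$ solve the ODE, with $x_0=0$ and $x_t\ne0$ for $t>0$. Then $V(x_s)>0$ for $s>0$. Applying Lemma 3.4 from time $s$ and letting $s\to0$, we get $c_1t^\beta\le|x_t|\le Ct^\beta$. Thus $x=x^y$ with $y=x_1\in\mathcal A$. Moreover $\mathcal A$ is the maximal invariant subset of a fixed closed annulus, so it is compact, and it lies in $\{V>0\}$.

## 4 Construction of $\xi$

The purpose of this section is to prove the following.

**Proposition 4.1.** *Assume (L) and (S). There are $\kappa\in(0,1]$ and, on an extension of the probability space, a random vector $\xi\in\mathcal D$ with a density, such that almost surely $X_t-\Phi_t(\xi)=O(t^{\beta-\kappa})$ as $t\to\infty$.*

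We need three lemmas. Set

$$Y_\tau=e^{-\beta\tau}X_{e^\tau},\qquad w^\tau_t=e^{-\beta\tau}\big(W_{e^\tau(1+t)}-W_{e^\tau}\big).$$

By homogeneity, $t\mapsto e^{-\beta\tau}X_{e^\tau(1+t)}$ is a solution starting from $Y_\tau$ and driven by $w^\tau$. For every $L>0$ and $b<\beta-H$, the growth of fBm gives almost surely

$$\sup_{0\le t\le e^L-1}|w^\tau_t|=o(e^{-b\tau}). \tag{4.1}$$

**Lemma 4.2.** *Assume (L). Almost surely, for all $L>0$ and $b<\beta-H$,*
$$\sup_{0\le s\le L}|Y_{\tau+s}-\phi_s(Y_\tau)|=o(e^{-b\tau}).$$
*The limit set of $Y$ is a connected subset of $\mathcal R$.*

*Proof.* By Proposition 3.1, $Y$ eventually stays in a compact annulus, near which $f$ is Lipschitz. The estimate follows from (2.1), (4.1) and Gronwall's lemma. The result on limit sets recalled in Section 2.1 gives the rest. ∎

For $s\ge1$, let $N_s$ be the event that $X$ does not vanish on $[s-1,s]$ and $\int_{s-1}^s\|Df(X_t)\|dt<1/2$. Since $\|Df(x)\|\le C/\rho(x)$, Proposition 3.1 shows that almost surely $N_s$ holds for all large $s$.

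**Lemma 4.3.** *Let $Q$ be the law of $W_{s+\cdot}-W_s$. Restricted to $N_s$, the law of $(X_s,W_{s+\cdot}-W_s)$ is absolutely continuous with respect to $m\otimes Q$.*

*Proof.* Put

$$\zeta=\|u\|_{L^2}^{-2}\int u(r-s+1)\,dB_r,\qquad W'_t=W_t-\chi(t-s+1)\zeta\quad(t\ge0).$$

By (2.3), the nondegenerate Gaussian vector $\zeta$ is uncorrelated with $W'$, hence independent of it. The path $W'$ agrees with $W$ up to time $s-1$, and has the same increments as $W$ after time $s$. So it determines both $X_{s-1}$ and $W_{s+\cdot}-W_s$.

Fix $W'$. The values of $\zeta$ for which $N_s$ holds form an open set. On this set $\zeta\mapsto X_s$ is $C^1$, with derivative

$$\int_{s-1}^sJ_t\,\chi'(t-s+1)\,dt,$$

where $J_t$ is the linearized flow from time $t$ to time $s$. As $\|J_t-I\|\le e^{1/2}-1<1$, this derivative is invertible. The map is therefore a local diffeomorphism, so preimages of null sets are null. Fubini's theorem concludes the proof. ∎

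Now let $\Lambda$ be a split set, and fix $b$ with $b_2<b<\min(b_1,\beta-H)$. Choose $L$ so large that, with $T=\phi_L$ and $q=e^{bL}$,

$$q\,\|DT|_{E^s}\|\le\tfrac13,\qquad q^{-1}\|(DT|_{E^c})^{-1}\|\le\tfrac13\qquad\text{on }\Lambda. \tag{4.2}$$

Let $\mathcal N$ be a compact neighbourhood of $\Lambda$ on which $T$ is defined. Consider $C^1$ maps $T_k$, $k\ge0$, and an orbit $y_{k+1}=T_k(y_k)$ with $y_0=y$, such that

$$\|T_k-T\|_{C^1(\mathcal N)}\le\eta q^{-k},\qquad\operatorname{dist}(y_k,\Lambda)\le\eta\qquad(k\ge0). \tag{4.3}$$

Around this orbit we define one tube of unperturbed orbits and one of perturbed orbits:

$$\begin{aligned}\mathcal T_n(y)&=\{x:\ |T^kx-y_k|\le rq^{-k}\text{ for }0\le k\le n\},\\ \widetilde{\mathcal T}_n(y)&=\{y':\ |y'_k-y_k|\le2rq^{-k}\text{ for }0\le k\le n\}.\end{aligned}$$

**Lemma 4.4.** *There are $r,\eta,C_*>0$ such that (4.3) implies, for all $n\geq1$,*

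$$m(\mathcal T_n(y))>0,\qquad m(\widetilde{\mathcal T}_n(y))\le C_*\,m(\mathcal T_n(y)).$$

*Proof.* See Section 6. ∎

*Proof of Proposition 4.1.* **Step 1: a countable partition.** Take one of the split sets $\Lambda$ of (S), with the constants above, and an integer $\tau_0\geq1$. Write $t_0=e^{\tau_0}$ and $w=W_{t_0+\cdot}-W_{t_0}$.

For $y\in\mathcal N$, let $T_k(y)$ be $e^{-\beta L}$ times the value at time $e^L-1$ of the solution starting from $y$ and driven by $w^{\tau_0+kL}$. When this driving path is small, the solution stays away from the origin. Then $T_k$ is well defined, and

$$\|T_k-T\|_{C^1(\mathcal N)}\le C\sup_{t\le e^L-1}|w_t^{\tau_0+kL}| .$$

The maps $T_k$ depend only on $w$, and $y_k=Y_{\tau_0+kL}$ is one of their orbits as long as it stays in $\mathcal N$.

By Lemma 4.2, $Y$ converges to one of the sets $\Lambda$. Together with (4.1), this shows that almost surely there is a pair $(\Lambda,\tau_0)$ for which both (4.3) and $N_{t_0}$ hold. On each such event, $(Y_{\tau_0},w)$ has a density with respect to $m\otimes Q$, by Lemma 4.3. We subdivide according to the size of this density and make the events disjoint. This gives a countable partition into events $\Omega'$, measurable with respect to $X$, on each of which $\Lambda$ and $\tau_0$ are fixed, (4.3) holds, and for some integer $j$

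$$\mathbb P\big(\Omega',\ (Y_{\tau_0},w)\in\cdot\,\big)\le j\;m\otimes Q .$$

**Step 2: finite horizon.** On $\Omega'$, choose $\xi_n$ uniformly at random in $\mathcal T_n(Y_{\tau_0})$. For fixed $w$ and $x$, let $E_{w,x}$ be the set of $y$ such that (4.3) holds and $x\in\mathcal T_n(y)$. If $y\in E_{w,x}$, the triangle inequality gives $E_{w,x}\subset\widetilde{\mathcal T}_n(y)$. By Lemma 4.4, it follows that

$$m(E_{w,x})\le C_*\,m(\mathcal T_n(y))\qquad\text{for every }y\in E_{w,x}.$$

So the density at $x$ of the law of $\xi_n$, restricted to $\Omega'$, is at most

$$j\int Q(dw)\int_{E_{w,x}}\frac{dy}{m(\mathcal T_n(y))}\le jC_* .$$

This bound does not depend on $n$.

**Step 3: passage to the limit.** The laws of $(X,\xi_n)$ restricted to $\Omega'$ are tight, since the first marginal is fixed and the $\xi_n$ are bounded. Let $(X,\xi')$ be distributed according to a limit point. The marginal of $X$ is unchanged, and $\xi'$ has a density bounded by $jC_*$. The inequalities defining the tubes are closed conditions, so

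$$|T^k\xi'-Y_{\tau_0+kL}|\le rq^{-k}\qquad\text{for all }k\ge0 .$$

With Lemma 4.2, this gives $Y_\tau-\phi_{\tau-\tau_0}(\xi')=O(e^{-b\tau})$.

Put $\xi=t_0^\beta\xi'$. By (2.1) and homogeneity, $X_t-\Phi_{t-t_0}(\xi)=O(t^{\beta-b})$. Also $\Phi_t(\xi)-\Phi_{t-t_0}(\xi)=O(t^{\beta-1})$, because the drift at time $t$ has size $O(t^{\beta\gamma})$ and $\beta\gamma=\beta-1$. The $\phi$-orbit of $\xi'$ approaches $\mathcal A\subset\{V>0\}$, so $\xi\in\mathcal D$.

Summing these joint laws over the partition defines $\xi$ on the whole space, with an absolutely continuous law. We take for $\kappa$ the minimum of $1$ and of the finitely many values of $b$. ∎

## 5 Proof of the main theorems

*Proof of Theorem 2.2.* By Proposition 2.9 we may take

$$X^\varepsilon_t=x_\varepsilon X_{t/t_\varepsilon}=t^\beta Y_{\tau_\varepsilon+\log t}.$$

By (2.2), almost surely $|X^\varepsilon_t|\le C(t+t_\varepsilon)^\beta$, with a random $C$. From any sequence $\varepsilon\to0$, Lemma 4.2 allows us to extract a subsequence along which $Y_{\tau_\varepsilon+\cdot}\to\phi_\cdot(y)$ locally uniformly on $\mathbb R$, for some $y\in\mathcal R$. Along it, $X^\varepsilon\to x^y$. So the distance from $X^\varepsilon$ to the compact set $\{x^y:y\in\mathcal R\}$ tends to zero almost surely. This proves (1).

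For (2), homogeneity and Proposition 4.1 give

$$|X^\varepsilon_t-\Phi_t(x_\varepsilon\xi)|=x_\varepsilon|X_{t/t_\varepsilon}-\Phi_{t/t_\varepsilon}(\xi)|\le Ct_\varepsilon^\kappa(t+t_\varepsilon)^{\beta-\kappa}. \qquad∎$$

We record a consequence of this proof. Let $\Psi$ be bounded and continuous on path space, and let $\widehat\Psi$ be a bounded continuous extension to $\mathbb R^d$ of the function $y\in\mathcal A\mapsto\Psi(x^y)$. The subsequence argument shows that $\Psi(X^\varepsilon)-\widehat\Psi(Y_{\tau_\varepsilon})\to0$ almost surely. Under (S) we also have $Y_\tau-\phi_\tau(\xi)\to0$. Hence, for every initial point $z$,

$$\mathbb E\,\Psi(x_\varepsilon X_{\cdot/t_\varepsilon})-\mathbb E\,\widehat\Psi(\phi_{\tau_\varepsilon}(\xi))\to0 . \tag{5.1}$$

*Proof of Theorem 2.3.* The orbit of $\xi$ converges to a basic set. Since $\xi$ has a density, this set is almost surely an attractor. Let $p_i=\mathbb P(\xi\in W^s(\Lambda_i))$.

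Claims (1), (2) and (4) follow from (5.1) and the results of [BR75] recalled in Section 2.1. For (4), note that $\tau_\varepsilon$ is proportional to $\log(1/\varepsilon)$. If $\Lambda_i$ is an attracting hyperbolic closed orbit, every point $x$ of its basin has an asymptotic phase, that is, a point $\bar x\in\Lambda_i$ with $\phi_\tau(x)-\phi_\tau(\bar x)\to0$. Taking for $\nu_i$ the conditional law of $\bar\xi$ proves (3).

It remains to show that $p_i>0$. Choose a compact neighbourhood $\mathcal U$ of $\Lambda_i$, disjoint from the other basic sets, and $L>0$ such that $\phi_L$ maps $\mathcal U$ into its interior. Fix $e\in\Lambda_i$, and fix $K$ with $\mathbb P(G_0(0))>0$. By (3.3), $G_0(Ae)$ has positive probability for every $A$. On this event, put $s=A^{1/\beta}$ and

$$\widetilde Y_\tau=(se^\tau)^{-\beta}X_{1+s(e^\tau-1)} .$$

By (3.2), $\widetilde Y_0\to e$ as $A\to\infty$. The rescaled noise acting on $\widetilde Y$ during $[kL,(k+1)L]$ is $O(s^{1-\beta})$, uniformly in $k\geq0$. So for $A$ large, induction gives $\widetilde Y_{kL}\in\mathcal U$ for all $k$. As $\widetilde Y_\tau-Y_{\tau+\log s}\to0$, the limit set of $Y$ meets $\mathcal U$. It is therefore contained in $\Lambda_i$. ∎

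*Proof of Theorem 2.6.* By (5.1) and (E), for every $z$,

$$\Psi_\varepsilon(z):=\mathbb E_z\Psi(x_\varepsilon X_{\cdot/t_\varepsilon})\to\mathbf P_\mu(\Psi). \tag{5.2}$$

The case $z=0$ is (1). Now let $H=1/2$, so that $\varepsilon^2=x_\varepsilon^{1+\gamma}$. Fix $R'\geq1$, and let $\sigma_\varepsilon$ be the first time at which $|X^\varepsilon|\le R'x_\varepsilon$.

*Before $\sigma_\varepsilon$.* Let $\mathcal C$ be the cone over the focusing set. By compactness there are $\ell_0,\delta_0>0$ and $\lambda<1$ with the following property. A solution which starts at a unit vector of $\mathcal C$, and is driven by a path bounded by $\delta_0$, lies at time $\ell_0$ in $\mathcal C\cap\{|x|\le\lambda\}$.

Consider $X^\varepsilon$ started at a point of $\mathcal C$ of norm $r$. By scaling and Doob's inequality, it lies in $\mathcal C\cap\{|x|\le\lambda r\}$ after time $\ell_0r^{1-\gamma}$, except with probability at most

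$$C\varepsilon^2r^{1-\gamma}r^{-2}=C(x_\varepsilon/r)^{1+\gamma}.$$

We iterate this with the strong Markov property as long as $r>R'x_\varepsilon$. Both the durations and the probabilities of failure are bounded by geometric series. So the ball of radius $R'x_\varepsilon$ is reached within time $Cr^{1-\gamma}$, except with probability at most $C(R')^{-1-\gamma}$.

For small $\eta>0$, $X^\varepsilon$ converges uniformly on $[0,t_b-\eta]$ to $\Phi_\cdot(x_0)$. The point $\Phi_{t_b-\eta}(x_0)$ is interior to $\mathcal C$ and has norm $O(\eta^\beta)$. Therefore

$$\limsup_{\varepsilon\to0}\mathbb P(|\sigma_\varepsilon-t_b|>C\eta)\le C(R')^{-1-\gamma}. \tag{5.3}$$

By (2.2), $|X^\varepsilon|\le C\eta^\beta+o(1)$ on $[t_b-\eta,t_b+2C\eta]$.

*After $\sigma_\varepsilon$.* Since $f$ is sublinear, the Girsanov density of $X$ on $[0,1]$ with respect to $z+W$ has a second moment which is bounded for $|z|\le R'$. Hence, for these $z$ and all Borel sets $E$,

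$$\mathbb P_z(X_1\in E)\le C_{R'}\,\Gamma(E)^{1/2},$$

where $\Gamma$ is the centered Gaussian measure with covariance $2I$. The convergence in (5.2) is bounded, and it holds in $\Gamma$-measure. So $\mathbb E_z\Psi_\varepsilon(X_1)\to\mathbf P_\mu(\Psi)$ uniformly for $|z|\le R'$.

By the strong Markov property, the law of $X^\varepsilon_{\sigma_\varepsilon+t_\varepsilon+\cdot}$ given $\sigma_\varepsilon<\infty$ converges to $\mathbf P_\mu$. We combine this with (5.3), and let $\varepsilon\to0$, then $\eta\to0$, then $R'\to\infty$. ∎

## 6 Some technical estimates

*Proof of Lemma 4.4.* We write both families of orbits as solutions of boundary value problems with the same linear part.

**Coordinates.** Let $d_c,d_s$ be the dimensions of $E^c,E^s$. Give $\mathbb R^{d_c}\times\mathbb R^{d_s}$ the maximum of the two Euclidean norms, and write its elements as $w=(w^c,w^s)$. Choose $z_k\in\Lambda$ with $|y_k-z_k|\le\eta$. Choose linear maps $P_k:\mathbb R^{d_c}\times\mathbb R^{d_s}\to\mathbb R^d$ which send the two factors isometrically onto $E^c_{z_k}$ and $E^s_{z_k}$. Then $\|P_k^{\pm1}\|\le C_0$, for a constant $C_0\geq1$ depending only on $\Lambda$. Set

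$$A_k=q\,P_{k+1}^{-1}DT(y_k)P_k .$$

We have $|z_{k+1}-Tz_k|\le C\eta$, and the splitting is uniformly continuous. So by (4.2), for $\eta$ small, the diagonal blocks of $A_k$ satisfy $\|A_k^{ss}\|\le1/2$ and $\|(A_k^{cc})^{-1}\|\le1/2$, and the off-diagonal blocks have norm at most $1/4$.

On sequences $\mathbf w=(w_0,\dots,w_n)$, with the supremum norm, define

$$\mathcal L\mathbf w=\big(w_0^s;\ (w_{k+1}-A_kw_k)_{0\le k<n};\ w_n^c\big).$$

Without the off-diagonal blocks, one inverts $\mathcal L$ by solving the $s$-components forwards and the $c$-components backwards, and the inverse has norm at most $2$. By a Neumann series, $\|\mathcal L^{-1}\|\le4$ for all $n$.

Let $S_k$ stand either for $T$ for all $k$, or for $T_k$ for all $k$. In the variables $w_k=q^kP_k^{-1}(x_k-y_k)$, the recursion $x_{k+1}=S_k(x_k)$ reads $w_{k+1}=A_kw_k+R_k(w_k)$, where

$$R_k(w)=q^{k+1}P_{k+1}^{-1}\big[S_k(y_k+q^{-k}P_kw)-y_{k+1}\big]-A_kw .$$

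Since $T$ is $C^2$, (4.3) gives

$$|R_k(0)|\le C\eta,\qquad \epsilon_k:=\sup_{|w|\le2C_0r}\|DR_k(w)\|\le C(r+\eta)q^{-k}.$$

We choose $r$ and then $\eta$ so small that all the points involved are interior to $\mathcal N$, and

$$\sum_k\epsilon_k\le\frac1{16},\qquad|R_k(0)|\le\frac r{16C_0}.$$

**The Jacobian.** Put $\mathcal G(\mathbf w)=\mathcal L\mathbf w-(0;(R_k(w_k))_k;0)$. This map is injective on the ball of radius $2C_0r$. Its derivative is $\mathcal L-\sum_kN_k$, where $N_k$ has rank at most $d$ and norm at most $\epsilon_k$.

Subtract the $N_k$ from $\mathcal L$ one at a time. All the intermediate operators have inverses of norm at most $8$. So the $k$-th step multiplies the determinant by a factor between $(1-8\epsilon_k)^d$ and $(1+8\epsilon_k)^d$. It follows that

$$2^{-d}\le\frac{|\det D\mathcal G|}{|\det\mathcal L|}\le2^d .$$

Orbits are the sequences for which the middle components of $\mathcal G$ vanish. For an orbit, set $\Theta(w_0)=(w_0^s,w_n^c)$. The change of variables from $\mathbf w$ to $w_0$ and these middle components is triangular, with determinant one. Hence $|\det D\Theta|=|\det D\mathcal G|$ along orbits.

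**The volumes.** Take $S_k=T_k$. The orbits starting in $\widetilde{\mathcal T}_n(y)$ lie in the ball of radius $2C_0r$. On them $\Theta$ is injective, with values in a ball of the same radius. Therefore

$$m(\widetilde{\mathcal T}_n(y))\le Cr^d/|\det\mathcal L| .$$

Now take $S_k=T$. If $|(\omega^c,\omega^s)|\le r/(16C_0)$, the map

$$\mathbf w\mapsto\mathcal L^{-1}\big(\omega^s;(R_k(w_k))_k;\omega^c\big)$$

is a contraction of the ball of radius $r/C_0$. Its fixed point is an orbit which starts in $\mathcal T_n(y)$ and has boundary values $\Theta=(\omega^s,\omega^c)$. So the image of this tube under $\Theta$ contains a ball of radius $r/(16C_0)$, and

$$m(\mathcal T_n(y))\ge C^{-1}r^d/|\det\mathcal L| .$$

The operator $\mathcal L$ is the same in the two estimates, and the lemma follows. ∎

*Proof of Corollary 2.4.* In the variables $\theta=y/|y|$ and $\varrho=|y|^{\gamma-1}$, the equation $\dot y=g(y)$ becomes, after division by $\varrho$,

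$$\theta'=F(\theta),\qquad\varrho'=1-(1-\gamma)a(\theta)\varrho. \tag{6.1}$$

This time change is bounded above and below near $\mathcal A$.

(1) Take $V=|x|$. The second equation in (6.1) is affine and uniformly contracting, so every complete orbit of $F$ has exactly one bounded lift. The set $\mathcal R$ projects into the chain recurrent set of $F$. It therefore consists of the lifts of the finitely many equilibria and closed orbits of $F$. The linearization of (6.1) is triangular, with one additional contracting direction. So these lifts are hyperbolic, and they are attracting exactly when their projections are.

(2) Here $a=(1+\gamma)h$ and $F=\nabla h$. These do not vanish together, so (L) holds with $V=U$. The field $g$ is the gradient of $U-\beta|y|^2/2$. By (6.1), its zeros correspond to the critical points of $h$ at which $h>0$. They are hyperbolic, and they are attracting exactly at the local maxima. A gradient flow with finitely many zeros has no other chain recurrent point, so Theorem 2.3(2) applies.

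(3) We have $\frac d{d\tau}|y|=\beta(|y|^\gamma-|y|)$, so $\mathcal A$ is the unit sphere. By (2.1) and homogeneity,

$$D\phi_\tau(y)f(y)=e^{-\tau}f(\phi_\tau(y)).$$

Thus $\mathbb Rf$ is an invariant complement of the tangent space of the sphere, contracted at rate $1$. Basic sets of $F$ are therefore basic sets of $\phi$. For the last claim, the whole sphere is split, with $E^s=\mathbb Rf$, $b_1=1$ and $b_2=\|DF\|_\infty$. ∎

*Proof of Proposition 2.5.* We write $X^{(\omega)}$ for the solution with $\varepsilon=1$ and $z=0$, for $\omega\in[0,1]$. Let $\Sigma(\theta)=\int_0^\theta d\theta'/\psi(\theta')$, seen as a diffeomorphism from the unit circle onto $\mathbb R/\Sigma(2\pi)\mathbb Z$. The function

$$I_\omega(x)=\Sigma(\arg x)-\frac\omega\beta\log|x|$$

is constant along the flow of $f$, and its gradient is $O(1/|x|)$.

Suppose that $|X^{(\omega)}_t|\ge ct^\beta$ and $|W_t|\le t$ for all $t\ge s$, with $s$ large. On each interval $[t,2t]$, Gronwall's lemma shows that $X^{(\omega)}$ differs by $O(t)$ from the deterministic orbit through $X^{(\omega)}_t$. Summing over dyadic intervals, we see that $I_\omega(X^{(\omega)}_t)$ has a limit $\mathcal I_\omega$, and

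$$\operatorname{dist}\big(\mathcal I_\omega,I_\omega(X^{(\omega)}_s)\big)\le Cs^{1-\beta}, \tag{6.2}$$

uniformly in $\omega$. By Proposition 3.1, $\mathcal I_\omega$ exists almost surely.

For fixed $s$, we have $X^{(\omega)}_s\to X^{(0)}_s$ almost surely as $\omega\to0$, by compactness and path-by-path uniqueness. By Proposition 3.1, $|X^{(0)}_s|>c_1s^\beta/2$ with probability close to one when $s$ is large. The constants in Lemma 3.4 are uniform in $\omega$, so this lower bound propagates to all later times, with a smaller constant. Hence (6.2) holds with probability close to one, for large $s$ and then all small $\omega$. It follows that $\mathcal I_\omega\to\mathcal I_0$ in probability.

By rotation invariance, $\mathcal I_0$ is the image under $\Sigma$ of a uniform angle. Its law is not uniform, since $\psi$ is not constant. So the law of $\mathcal I_\omega$ is not uniform for small $\omega$. Finally $|Y_\tau|\to1$, and therefore

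$$\Sigma(\arg X^\varepsilon_1)=\mathcal I_\omega+\omega\tau_\varepsilon+o(1).$$

The translates of a non-uniform law on a circle do not converge. ∎
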